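\documentclass{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dep}{depth}

\begin{document}

\title{Width and classification of complete manifolds with pinched
positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k+1\le cn$, where $c>0$ is an absolute constant. We show that a
complete $n$-manifold with scalar curvature at least one and
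$|Rm|^2\le\beta|Ric|^2$, $\beta<2/(n-k-2)$, has Urysohn $k$-width at
most $C(n,\beta)$. The threshold is sharp for each $k$. We also classify
these manifolds up to diffeomorphism. No upper bound on the curvature
and no noncollapsing are assumed.
\end{abstract}

\section{Introduction}

Let $M$ be a Riemannian manifold of dimension $n$, with curvature tensor
$Rm$, Ricci tensor $Ric$ and scalar curvature $R$. One says that $M$ has
\emph{Urysohn $k$-width} at most $C$ if it has an open cover of
multiplicity at most $k+1$ by sets of diameter at most $C$. Then $M$
maps to a $k$-dimensional complex with fibers of diameter at most $C$.
Positive curvature should make a manifold thin in this sense, and its
topology should be built along the complex. The model case is positive
isotropic curvature (PIC), where the complex is expected to be a graph.
Following Hamilton \cite{Ha97} and Chen--Zhu \cite{CZ}, the topological
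side of this picture was settled in dimension four in \cite{CTZ}.

\medskip
\textbf{Theorem (Chen--Tang--Zhu).} \textit{Every compact four-manifold
with PIC is an orbifold connected sum of spherical orbifolds.}
\medskip

For higher dimensions see Brendle \cite{Br} and Brendle--Tsiamis
\cite{BT}. Huang \cite{Hg1,Hg2} treated complete manifolds with
uniformly positive isotropic curvature, assuming bounded geometry. The
metric side of the picture was proposed in \cite{Gr}.

\medskip
\textbf{Conjecture (Gromov).} \textit{If a compact $n$-manifold has
isotropic curvature at least one, then its universal cover has Urysohn
$1$-width at most $C(n)$.}
\medskip

Chow and Wang \cite{CW} recently disproved this. Their examples are
warped products of a surface with $\Sp^{n-2}$, and the curvature of
$\Sp^{n-2}\times\RR^2$ lies on the boundary of the PIC cone. On the
other hand, a bound for the $(n-2)$-width under $R\ge1$ alone is proved
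in the preprint \cite{OA}. This suggests looking, for each $k$, for a
condition that keeps the curvature away from that of
$\Sp^{n-k-1}\times\RR^{k+1}$ and bounds the $k$-width. We use the ratio
$$\gamma=\frac{|Rm|^2}{|Ric|^2},\qquad\text{for which}\qquad
\gamma(\Sp^{n-j}\times\RR^j)=\frac{2}{n-j-1}.$$
We prove both sides of the picture for this condition, on arbitrary
complete manifolds and orbifolds.

\medskip
\textbf{Main Theorem.} \textit{There is an absolute constant $c>0$ with
the following property. Let $k\ge0$, $k+1\le cn$ and
$$\frac{2}{n-k-1}<\beta<\frac{2}{n-k-2}.$$
Let $M$ be a connected $n$-dimensional manifold or orbifold.}

\textit{(1) Every complete metric on $M$ with $R\ge1$ and
$|Rm|^2\le\beta|Ric|^2$ has Urysohn $k$-width at most $C(n,\beta)$.}

\textit{(2) Such a metric exists if and only if $M$ is diffeomorphic to
the boundary of a finite or infinite orbifold $k$-handlebody.}
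\medskip

Handlebodies are defined in section 2. Attaching a handle of index one
changes the boundary by an orbifold connected sum. The upper bound on
$\beta$ is sharp, since $\Sp^{n-k-1}\times\RR^{k+1}$ has infinite
$k$-width. Here are two consequences.

\medskip
\textbf{Corollary 1.} \textit{Let $k+1\le cn$. If a compact $n$-manifold
has $R>0$ and $(n-k-2)|Rm|^2<2|Ric|^2$, then its covering spaces have
uniformly bounded Urysohn $k$-width.}

\begin{proof}
After scaling, all of them satisfy (1) with the same $\beta$.
\end{proof}

Let $Rm^\circ$ be $Rm$ minus its constant curvature part. Huisken
\cite{Hu} and Margerin \cite{Ma} proved sphere theorems under the
pinching condition below, with $\alpha$ of order $1/n$. We can take
$\alpha$ independent of the dimension.

\medskip
\textbf{Corollary 2.} \textit{Let $0<\alpha\le c/2$ and $n\ge2/c$. A
complete $n$-manifold with $R\ge1$ and
$|Rm^\circ|^2\le\frac{2\alpha}{n(n-1)}R^2$ has Urysohn
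$\lfloor\alpha n\rfloor$-width at most $C(n,\alpha)$.}

\begin{proof}
As $|Ric|^2\ge R^2/n$, we have
$\gamma\le2(1+\alpha)/(n-1)<2/(n-\lfloor\alpha n\rfloor-2)$.
\end{proof}

The proof constructs a Ricci flow with surgery in which $|Rm|\le A/t$
and distances shrink by a bounded amount, with constants depending only
on $n$ and $\beta$. In the usual theory the constants depend on the
initial metric through the noncollapsing estimate, which is not
available here. Instead we cut a hole, without warning from any
curvature threshold other than $1/t$, wherever the geometry is close to
a possibly collapsed quotient of $\Sp^{n-j}\times\RR^j$. A strong
maximum principle for $\gamma$ shows that this keeps $tR$ bounded. A
path of unit length may cross arbitrarily many surgery regions, so we
also arrange that a surgery does not shorten the paths which pass
through it.

Several tools are borrowed. The bending of the cylinder is Hamilton's
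\cite{Ha97}. The derivative estimates are modelled on those of
Huisken--Sinestrari \cite{HS}. Solving the flow on shrinking domains is
due to Hochard \cite{Hoc} and Simon--Topping \cite{ST}. Our canonical
spheres are a parametrized variant of those of Lagac\'e--Lynch
\cite{LL}. The metrics in (2) come from the construction of
Gromov--Lawson \cite{GL}, as extended to curvature cones by Hoelzel
\cite{Hoe}. For mean curvature flow, surgeries of higher index appear in
\cite{Sz} and \cite{BSW}.

We have not computed $c$, and the theorem is empty for $n<1/c$. It does
not apply to general PIC metrics. In particular, we leave open whether
isotropic curvature at least one bounds the $2$-width.

Section 2 contains the definitions, the examples and the basic facts on
Ricci flow. Section 3 describes almost cylindrical regions, and section
4 constructs the flow. The Main Theorem is deduced in section 5. An
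algebraic inequality is proved in section 6.

\section{Orbifold handlebodies}

Orbifold singularities need not be isolated. A \emph{handle of index
$j$} is an orbifold $(D^j\times D^{n+1-j})/\Gamma$, where
$\Gamma\subset O(j)\times O(n+1-j)$ is finite. It is attached along
$(\partial D^j\times D^{n+1-j})/\Gamma$, and corners are rounded.
Suppose that $H_1,H_2,\dots$ are attached successively, starting from
the empty set. For $a<b$ we say that $H_b$ \emph{rests on} $H_a$ if they
meet, and we extend this relation by transitivity.

\begin{definition}
An orbifold $k$-handlebody is the union of a finite or infinite sequence
of handles of index at most $k$ in which only finitely many handles rest
on any given one.
\end{definition}

The last condition holds for any locally finite decomposition ordered by
index. Handles will arise as follows. Let $D$ be a compact, possibly
ineffective, orbifold of dimension $j\le k$, and let $E\to D$ be a
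Euclidean orbibundle of rank $n+1-j$. Orbifolds carry Morse functions
\cite{He}, so $D$ is built on $\partial D$ from pieces
$(D^i\times D^{j-i})/\Gamma$. Over each piece $E$ comes from a
representation of $\Gamma$. Hence \emph{attaching the disc bundle of $E$
along its restriction to $\partial D$ amounts to attaching finitely many
handles of index at most $k$.}

Write $W$ for the Weyl tensor. The inequality $\gamma\le b$ reads
\begin{equation}\label{cone}
|W|^2+\Big(\frac4{n-2}-b\Big)|Ric^\circ|^2
\le\Big(\frac bn-\frac2{n(n-1)}\Big)R^2 .
\end{equation}
For $\frac2{n-1}<b<\frac4{n-2}$ and $R>0$ it defines a convex cone, on
which $|Rm|\le CR$.

\begin{proposition}\label{examples}
Let $n,k,\beta$ be as in the Main Theorem. The boundary of an orbifold
$k$-handlebody has a complete metric with $R>1$ and $\gamma<\beta$.
\end{proposition}

\begin{proof}
The open convex cone $\mathcal C=\{R>0,\gamma<\beta\}$ contains the
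curvature $Z_j$ of $\Sp^{n-j}\times\RR^j$ for $j\le k$. The boundary of
a $0$-handle gets a small round metric. Suppose the next handle has
index $j\ge1$. Lift the current metric $g$ to
$\Sp^{j-1}\times D^{n+1-j}$, and let $r$ be the distance to
$\Sp^{j-1}\times\{0\}$. All steps below are $\Gamma$-equivariant.

Replace a thin tube by the hypersurface in its product with $\RR$ given
by a unit speed curve in the $(r,t)$-plane, making the angle
$\theta\in[0,\pi/2]$ with $-\partial_r$. By the Gauss equation its
curvature is
$$Rm_g+\frac{\sin^2\theta}{r^2}
\Big(Z_j+O(r)+O\big(r|\theta'|/\sin\theta\big)\Big).$$
A slight initial bend preserves the open conditions. After that they are
preserved as long as $r\theta'/\sin\theta$ is small. This allows
$\sin\theta=(r_1/r)^{a}$ with $a>0$ small, so we reach $\theta=\pi/2$ at
an arbitrarily small positive radius. The metric now ends in a cylinder
over the boundary of a tube.

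Deform $g$ linearly to the standard product metric. The boundaries of
the tubes of this radius form an isotopy, and the cylinders over them
have curvature $r^{-2}(Z_j+O(r))$. Run through their metrics slowly
along the cylinder, and close up with a product $D^j\times\Sp^{n-j}(r)$.

If there are infinitely many handles, each compact set is changed only
finitely often. To obtain completeness we carry along a function $f$
with Lipschitz constant less than one. On a $0$-handle $H_b$ put $f=b$.
For any other $H_b$, pull $f$ back to the bent hypersurface, interpolate
to the constant $b$ along a sufficiently long cylinder, and only then
run through the isotopy. The set $\{f\le N\}$ lies in a small
neighborhood of $H_1,\dots,H_N$ and the handles resting on them. So $f$
is proper.
\end{proof}

We turn to the Ricci flow $\partial_tg=-2Ric$, and put
$\Box=\partial_t-\Delta$. Let $\cR$ be the curvature operator, equal to
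the identity on the unit sphere, so that $|Rm|^2=4\|\cR\|^2$. In an
evolving orthonormal frame $\Box\cR=2Q(\cR)$, where
$Q(\cR)=\cR^2+\cR^\#$ \cite{Ha86}. Put
$\cB=\sum R_{ikjl}Ric_{ij}Ric_{kl}$. The next result is proved in the
Appendix.

\begin{proposition}\label{alg}
There is an absolute constant $\eps\in(0,\frac1{100})$ such that, if
$n\ge1/\eps$, $R>0$ and $\gamma\le2(1+\eps)/(n-1)$, then
$$4\la Q(\cR),\cR\ra\le\gamma\cB .$$
Equality holds only if $\cR$ is the curvature operator of a round
cylinder $\Sp^{n-j}\times\RR^j$, $j\ge0$.
\end{proposition}

We take $c=\eps/4$. The proposition then applies whenever
$\gamma\le2/(n-k-2)$, and this number is less than $2.1/n$. The
decomposition of $\nabla Rm$ and the contracted Bianchi identity give
(see \cite[Lemma 4.3]{Hu})
\begin{gather*}
|\nabla Rm|^2\ge\frac{4|\nabla Ric|^2}{n-2}-\frac{2|\nabla R|^2}{(n-1)(n-2)},\\
|\nabla Ric|^2\ge\frac{3n-2}{2(n-1)(n+2)}|\nabla R|^2 .
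\end{gather*}
So $|\nabla Rm|^2\ge\frac8{3n-2}|\nabla Ric|^2$, and hence
\begin{equation}\label{kato}
\frac{12}{5n}|\nabla Ric|^2\le\frac9{10}|\nabla Rm|^2 .
\end{equation}
The quotient rule now yields
\begin{equation}\label{evol}
\Box\gamma-2\la\nabla\log|Ric|^2,\nabla\gamma\ra
\le-\frac{\frac15|\nabla Rm|^2+4\big(\gamma\cB-4\la Q(\cR),\cR\ra\big)}{|Ric|^2}
\le0 .
\end{equation}

In a possibly incomplete orbifold, $\dep(x)$ denotes the supremum of the
radii of compact closed balls centered at $x$. We use three standard
facts, whose proofs apply equally to orbifolds. Their constants depend
only on $n$.

\medskip
(F1) If $|Rm|\le K$, there is a Ricci flow on $\{\dep>CK^{-1/2}\}$,
starting from the given metric, which exists for time $(CK)^{-1}$ and
has $|Rm|\le CK$. This is Hochard's conformal completion
\cite{Hoc,ST} followed by Shi's existence theorem \cite{Sh}.

(F2) A curvature bound gives interior bounds for all derivatives of
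curvature \cite{Sh}. The derivatives up to any order for which there are
initial bounds are bounded up to the initial time
\cite[Theorem 3.29]{MT}.

(F3) If $|Rm|\le K$, then $\partial_td_t\ge-C\sqrt K$, and
$\Box\,d_t(x,\cdot)\ge-C\sqrt K$ in the barrier sense where
$d_t\ge K^{-1/2}$ \cite[Lemma 8.3]{P}.

\begin{lemma}\label{mp}
Suppose $|Rm|\le K$ on $\overline{B}_0(x,\lambda)\times[0,T]$, where the
ball is compact, $\lambda\sqrt K\ge10$ and $KT$ is small. Let $f\le F$
there, with $f\le0$ initially and $\Box f\le CKf$ in the barrier sense
where $f>0$. Then $f(x,t)\le C'Fe^{-\lambda\sqrt K/2}$.
\end{lemma}

\begin{proof}
Let $\hat d$ be a smooth nondecreasing function of $d_t(x,\cdot)$ which
is constant for $d_t\le K^{-1/2}$ and equals $d_t$ for
$d_t\ge2K^{-1/2}$. By (F3), the function
$F\exp(\sqrt K(\hat d-\lambda/2)+C''Kt)$ is a strict supersolution. It
exceeds $f$ on the parabolic boundary.
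\end{proof}

\section{Almost cylindrical regions on orbifolds}

\begin{definition}
A point $x$ with $R(x)=r^{-2}$ is \textbf{$\delta$-cylindrical}, of
scale $r$ and rank $j\le k$, if the following holds for the metric
$r^{-2}g$. The ball $\overline B(x,1/\delta)$ is compact. At each of its
points the curvature tensor, in some orthonormal frame, is within
$\delta$ of that of $\Sp^{n-j}\times\RR^j$ with scalar curvature one,
and $|\nabla^pRm|\le\delta$ for $1\le p\le1/\delta$.
\end{definition}

The ball may be collapsed. We show that it is nevertheless a sphere
bundle, and we find a compact domain with almost flat boundary in the
base.

\begin{proposition}\label{struct}
Let $x_i\in(M_i,g)$ be $\delta_i$-cylindrical of rank $j$, with
$\delta_i\to0$. Put $m=n-j$ and scale so that $R(x_i)=m(m-1)$. Fix
$s_0\ge10$. Along a subsequence there are open sets $V_i\ni x_i$ of
uniformly bounded diameter with the following properties.

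(a) $V_i$ is the unit sphere bundle of a Euclidean orbibundle $E$ with a
metric connection over a $j$-dimensional Riemannian orbifold $(N,h)$.
Let $\bar g=h+g^V$ be the connection metric with unit round fibers. In
local trivializations, $h$ and the connection converge smoothly to flat
ones, and $g$ and $\bar g$ converge to the product metric.

(b) Either $V_i$ is a compact component of $M_i$, or there is a smooth
function $z$ on $N$ such that $z(x_i)\ge5$ and $\{z\ge-3\}$ is compact.
On $\{|z|\le3\}$, the quantities $|\nabla z|-1$ and $\nabla^pz$,
$2\le p\le10$, are bounded by $C(n)/s_0$.

(c) If unit speed minimizing geodesics ending in $V_i$ have lengths
tending to infinity, the vertical parts of their final velocities tend
to zero.
\end{proposition}

\begin{proof}
Call a map from a manifold to $M_i$ \emph{\'etale} if it locally lifts
to diffeomorphisms onto open subsets of uniformizing charts. Let $f,f'$
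be \'etale, and let $\psi$ be a germ of diffeomorphism with
$f'\circ\psi=f$. Then $\psi$ is an isometry of the pulled back metrics.
It continues along any path for as long as its image stays in a compact
set.

Step 1: Unwrapping. Let $X=\Sp^m\times\RR^j$. Let $Y_\pm\subset X$ be
the products of the balls of radius $2\pi/3$ about the two poles with a
ball in $\RR^j$, whose radius tends to infinity slowly with $i$. Choose
a frame at $x_i$ adapted to the curvature, and transport it along a
geodesic of length $\pi$ in a spherical direction. The exponential maps
at the two ends give \'etale maps $Y_\pm\to M_i$. By the Jacobi
equation, the pulled back metrics converge smoothly to that of $X$.

Near the midpoint of the geodesic the two maps differ by a germ $\psi$
with the same $1$-jet as the identity. An isometry is determined by its
$1$-jet, so the continuations of $\psi$ along bounded paths converge to
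the identity. Since $Y_+\cap Y_-$ is simply connected, $\psi$ extends
over it after a slight shrinking. Glue $Y_+$ to $Y_-$ by $\psi$. We
obtain \'etale maps $\pi_i$ to $M_i$, defined on domains exhausting $X$,
such that $\pi_i^*g$ converges to the product metric.

Any two points with the same image are related by a \emph{deck germ},
meaning a germ $\psi$ with $\pi_i\circ\psi=\pi_i$. Deck germs with
source and target in a bounded set continue over arbitrarily large
domains, and subconverge to isometries of $X$. Pass to a subsequence for
which every such limit is attained along the whole sequence. The limits
then form a closed subgroup of $O(m+1)\times\mathrm{Isom}(\RR^j)$. Its
projection $H\subset\mathrm{Isom}(\RR^j)$ is closed.

Step 2: Canonical spheres. Let $\mathcal P$ be the manifold of maps
$\omega\mapsto(O\omega,y)$ from $\Sp^m$ to $X$, with $O\in O(m+1)$ and
$y\in\RR^j$. They are harmonic. As $m\ge3$, the kernel of their Jacobi
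operator is $T\mathcal P$ \cite{Sm}. For a map $f$ near $\mathcal P$ in
$C^{2,\alpha}$, let $\tau(f)$ be its tension field for $\pi_i^*g$. Let
$\Pi_f$ be the $L^2$-projection onto the eigenspaces of its Jacobi
operator with eigenvalues near zero. Consider the equation
$$(1-\Pi_f)\tau(f)=0 .$$
For the product metric, the linearization along $\mathcal P$ is onto the
image of $1-\Pi_f$ and has kernel $T\mathcal P$. By the implicit
function theorem and elliptic regularity, the solutions near any compact
part of $\mathcal P$ form a smooth manifold $\mathcal P_i$, which
converges smoothly to $\mathcal P$.

The group $O(m+1)$ acts freely on $\mathcal P_i$ by precomposition. The
evaluation map $\mathcal P_i\times_{O(m+1)}\Sp^m\to X$ is a
diffeomorphism onto its image. The normalized $L^2$-metric of
$\mathcal P_i$ gives a principal connection, and a metric $h$ on the
quotient. The equation and these structures are invariant under deck
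germs, and each deck germ extends along a whole sphere. So everything
descends to $M_i$. This gives (a) on the image of any fixed bounded set
of spheres.

The geodesics in (c) lift to $X$ and subconverge to a half-line without
conjugate points. Such a half-line is horizontal, which proves (c).

Step 3: The function $z$. Let $\mathcal K\subset\RR^j$ be the closed
convex hull of the orbit $H\cdot0$. It lies within a bounded distance of
the orbit. Otherwise, after moving far points of $\mathcal K$ by $H$, we
would find a half-line $tv$ in $\mathcal K$ with $|v|=1$ and
$\dist(tv,H\cdot0)=t$. Then the orbit, and hence $\mathcal K$, would lie
in $\{\la\cdot,v\ra\le0\}$, which is absurd.

If $\mathcal K=\RR^j$, then $H$ is cocompact, and the image of a large
bounded set is a whole component. Otherwise choose a compact set
$\mathcal K_0\ni0$ with $H\mathcal K_0=\mathcal K$, and let $V_i$ be the
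image of a much larger bounded set. Let $d$ be the distance in $N$ to
the image of $\mathcal K_0$. Its lift converges locally uniformly to
$\dist(\cdot,\mathcal K)$. With a radial mollifier $\zeta$ supported in
the unit ball, put
$$z(y)=s_0-\int_{T_yN}d(\exp_yv)\,\zeta(v)\,dv .$$
The lift of $z$ converges smoothly to
$s_0-\zeta*\dist(\cdot,\mathcal K)$. Outside a convex set, the distance
to it has unit gradient and Hessian at most $1/\dist$. This gives (b).
\end{proof}

\section{Solutions with surgery}

\subsection{A single surgery}

\begin{proposition}\label{surg}
There are $c_0\in(0,1)$ and $C_0>3$, depending only on $n$, such that
the following holds for all sufficiently small $\delta$. Let $x\in(M,g)$
be $\delta$-cylindrical with $R(x)=1$. One can replace an open set $U$,
with $B(x,1)\subset U\subset B(x,\frac1{8\delta})$, by a relatively
compact set $U'$, obtaining an orbifold $(M',g')$ with these properties.

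(i) There is a Euclidean orbibundle $E$ over a compact orbifold $D$ of
dimension at most $k$ such that $M'$ arises from $M$ by removing the
sphere bundle over $D$ and gluing in the disc bundle over $\partial D$.
If $\partial D$ is empty, so is $U'$.

(ii) On $U'$ we have $0.9\le R'\le C_0$ and
$|\nabla Rm'|,|\nabla^2Rm'|\le C_0$.

(iii) $U'$ is the union of a closed \textbf{new part}, where
$$R'\ge1,\qquad\gamma'\le\gamma(x)-2c_0,$$
and an \textbf{old part}, identified with a subset of $U$, where
$$|g'-g|_{C^1}\le\tfrac1{100},\qquad R\le R'\le1.1R,\qquad
\gamma'+c_0\log R'\le\gamma+c_0\log R .$$
Moreover $g'=g$ within distance $1$ of $\partial U$.

(iv) Each point of $U'$ lies on a curve in $U'$ of length at most $C_0$,
which runs through the old part and then the new part, and along which
$\gamma'$ drops by at least $c_0$.

(v) Suppose $d(p,x)\ge\frac1{4\delta}$ and $s<\dep(p)$. Then
$(s-d(p,\cdot))_+$ extends from $M\setminus U$ to a $1$-Lipschitz
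function on $M'$.
\end{proposition}

\begin{proof}
It suffices to treat, for large $i$, a subsequence as in Proposition
\ref{struct}, with constants independent of the sequence. We use the
normalization of that proposition. If $V_i$ is a component, we discard
it. So assume that $z$ is given.

Step 1: The cap. Choose a smooth nondecreasing function $a(z)$ which
vanishes exactly for $z\le0$ and equals $1$ for $z\ge\frac1{10}$. Solve
$$\varphi\varphi''=-a\,(1+\varphi'^2),\qquad\varphi=1\ \text{ for }z\le0 .$$
The hypersurface $|w|=\varphi(z)$ in $\RR^{m+1}\times\RR$ has the
principal curvature $\kappa=\varphi^{-1}(1+\varphi'^2)^{-1/2}$ with
multiplicity $m$, and the principal curvature $a\kappa$. It is spherical
for $z\ge\frac1{10}$, so it closes up smoothly at some $z_1<2$. Also
$(\log\kappa)'=(a-1)\varphi'/\varphi\ge0$. Hence for $z>0$ it has
\begin{equation}\label{model}
R>m(m-1),\qquad
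\gamma=\frac{2(m-1+2a^2)}{(m-1+a)^2+ma^2}<\frac2{m-1}.
\end{equation}
Since $a$ is monotone, $1-\varphi$ and $\varphi'$ are $o(|\varphi''|)$
as $z\downarrow0$.

Put $U=\{z>-2\}\subset V_i$, $D=\{z\ge z_1\}\subset N$, and
$$U'=\{w\in E:\ -2<z\le z_1,\ |w|=\varphi(z)\}.$$
Identify $U'$ radially with $U$ over $\{z<z_1\}$. This gives (i). Let
$\hat g$ be the metric induced on $U'$ by the connection metric of $E$,
and set
$$g'=\hat g+\eta(1-|w|^2)\,h+\chi(z)(g-\bar g).$$
Here $\eta,z_0>0$ are small, and $\chi$ is a cutoff equal to $1$ for
$z\le z_0$ and to $0$ for $z\ge2z_0$. The old part is $\{z<z_0\}$. The
term with $\eta$ serves only to obtain (v).

Step 2: Curvature. On the old part
\begin{equation}\label{diff}
g'-g=\varphi'^2dz^2+(1-\varphi^2)(\eta h-g^V).
\end{equation}
So $Rm'-Rm=|\varphi''|(T+O(\eta)+o(1))$, where $o(1)$ is small for small
$z$ and large $s_0$ and $i$. Here $T$ is the Kulkarni--Nomizu product of
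$dz^2$ and $g^V$, which gives curvature one to the planes spanned by
$\partial_z$ and a vertical vector. At the cylinder, the derivatives of
$R$, $|Rm|^2$ and $|Ric|^2$ in the direction $T$ are $2m$, $0$ and
$2m(m-1)$. Thus $R'-R$ and $\gamma-\gamma'$ are both comparable to
$|\varphi''|$. This gives (iii) on the old part.

As $i\to\infty$ and then $s_0\to\infty$, the metric $g'$ becomes locally
$C^4$-close to a fixed model. The model is the product of the
hypersurface of Step 1 with $\RR^{j-1}$, modified by the $\eta$-term.
For small $\eta$ it still has $R>m(m-1)$ and $\gamma<2/(m-1)$ for all
$z>0$. Near $z=0$ this is the computation just made, and elsewhere it
follows from \eqref{model} and compactness. Fix $\eta$, then $z_0$, then
$c_0$, and then $s_0$. The rest of (ii)--(iv) follows, with the gradient
lines of $z$ as the curves in (iv).

Step 3: Distances. Let $f=(s-d(p,\cdot))_+$. By Proposition
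\ref{struct}(c), the vertical part of $df$ is $o(1)$ almost everywhere
on $U$, as $i\to\infty$. If $z_0$ is small in terms of $\eta$, then
\eqref{diff} gives
$$|df|_{g'}^2\le1-\tfrac{\eta}{2}(1-\varphi^2)\qquad\text{on the old part.}$$
Let $\bar f$ be the average of $f$ over the fibers. Then
$f-\bar f=o(1)$ and $|d\bar f|_h\le1+o(1)$. Because of the $\eta$-term,
$|d\bar f|_{g'}$ is less than a fixed number smaller than $1$ on
$\{z\ge z_0/2\}$. So we may interpolate from $f$ to $\bar f$ on
$\{z_0/2\le z\le z_0\}$. For large $i$ the result is $1$-Lipschitz.
\end{proof}

We call $U$ and $U'$ the \emph{site} of the surgery. The bundle
structure and $h$ are determined locally by $g$ and depend continuously
on it in the $C^\infty$ topology. The function $z$ is a mollified
$1$-Lipschitz function. Therefore \emph{surgeries on a smoothly
convergent sequence of regions converge smoothly along a subsequence.}

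We now fix $\delta=\delta(n)$, small also in terms of $c_0$ and $C_0$.

\subsection{A priori assumptions}

Fix $\beta<\beta_0<\beta_1<2/(n-k-2)$. Let $\sigma<c_0/\log C_0$ be a
small positive number, to be chosen, and let $L=L(\sigma)$ be large. Put
$$A=e^{1/\sigma},\qquad t_l=(1+A^{-2})^l,\qquad\lambda_l=Lt_l^{1/4}
\qquad(l\in\mathbb Z).$$
We only consider times $t\le2n$. Note that $\sum\lambda_l<\infty$.

A \emph{local solution} is built in stages. Suppose that $(M_l,g(t_l))$
is a relatively compact open subset of a Riemannian orbifold, with
$|Rm|\le CA/t_l$. Write $\Omega_l(a)=\{\dep>a\lambda_l\}\subset M_l$.
By (F1) there is a Ricci flow on $\Omega_l(1)\times[t_l,t_{l+1}]$ with
$|Rm|\le CA/t_l$. Restrict it to $\Omega_l(5)$. At time $t_{l+1}$,
perform a surgery at a $\delta$-cylindrical point with $tR\ge1$, and
repeat this until no such point is left. The result is $M_{l+1}$. Every
surgery has scale $r\le\sqrt t$.

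Set
\begin{gather*}
\rho=R+\frac1t,\qquad q=\frac{12}{5n}|Ric|^2-|Rm|^2+\frac1{t^2},\\
u=\beta_1-\gamma-\sigma\log(1+tR).
\end{gather*}
We shall maintain the following assumptions on $M_l$. The constants
$\Lambda_1,\Lambda_2$ depend only on $n$, and the errors $e_l$ increase
with $l$ and stay below $\min(\frac12,\beta_0-\beta)$.

\medskip
\textbf{(P) Pinching:} $R\ge1-e_l$ and $\gamma\le\beta+e_l$.

\textbf{(D) Derivatives:}
$$|\nabla Rm|\le(\Lambda_1+e_l)q^{3/4},\qquad
|\nabla^2Rm|+\rho^{-1}|\nabla Rm|^2\le(\Lambda_2+e_l)q .$$

\textbf{(C) Curvature bound:} $u>0$.
\medskip

Under (P), $q$ is comparable to $\rho^2$, and (C) implies $tR\le A$.

\begin{lemma}\label{PD}
If the assumptions hold on $M_l$, then (P) and (D) hold on
$\Omega_l(4)\times[t_l,t_{l+1}]$ with the error $e_{l+1}$. Surgery
preserves (P), (D) and (C). It does not decrease $u$ on the old part,
and it makes $u\ge c_0$ on the new part.
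\end{lemma}

\begin{proof}
We apply Lemma \ref{mp} three times, with $K=CA/t_l$ and
$\lambda=\lambda_l$. By (F2), the functions involved are at most
$C(A)t_l^{-2}$. So each application has an error at most
$$\eps_l=C(A)\,t_l^{-2}\exp(-Lt_l^{-1/4}).$$
We put $e_l=C\sum_{l'<l}\eps_{l'}$, which is as small as required for
large $L$.

The set of curvature operators satisfying (P) is closed and convex by
\eqref{cone}. By Proposition \ref{alg} it is invariant under
$\cR'=Q(\cR)$. So the distance $f_0$ from $\cR$ to this set satisfies
$\Box f_0\le CKf_0$, as in Hamilton's maximum principle \cite{Ha86}.
Since $R\ge\frac12$ on the set, this gives (P) on $\Omega_l(2)$.

There $\Box q\ge\frac15|\nabla Rm|^2-C\rho^3$ by \eqref{kato}, and
$\Box|\nabla Rm|\le C\rho|\nabla Rm|$. Put $\Lambda=\Lambda_1+e_l$ and
$f_1=|\nabla Rm|-\Lambda q^{3/4}$. By concavity of the power,
$$\Box f_1\le C\rho|\nabla Rm|
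-\tfrac34\Lambda q^{-1/4}\big(\tfrac15|\nabla Rm|^2-C\rho^3\big).$$
For large $\Lambda_1$ this is negative where $f_1>0$. The first half of
(D) follows on $\Omega_l(3)$. Using it and $\Box\rho\ge-\rho^2$, we get
\begin{align*}
\Box\frac{|\nabla Rm|^2}{\rho}
&\le-\frac2\rho\big|\nabla^2Rm-\nabla\log\rho\otimes\nabla Rm\big|^2+C\rho^3
\le-\frac{|\nabla^2Rm|^2}{\rho}+C\rho^3,\\
\Box|\nabla^2Rm|&\le C\rho|\nabla^2Rm|+C\rho^3 .
\end{align*}
So the difference $f_2$ of the two sides in the second half of (D)
satisfies
$$\Box f_2\le C\rho|\nabla^2Rm|-\rho^{-1}|\nabla^2Rm|^2+C\Lambda_2\rho^3 .$$
For large $\Lambda_2$ this is negative where $f_2>0$. This gives (D) on
$\Omega_l(4)$.

The statements on surgery follow from Proposition \ref{surg}(ii),(iii),
if $\Lambda_1,\Lambda_2$ are large in terms of $C_0$. On the new part,
$u'\ge u(x)+2c_0-\sigma\log C_0\ge c_0$.
\end{proof}

\begin{lemma}\label{sep}
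There is $\tau_*=\tau_*(n)>0$ such that, as long as (P) and (D) hold,
the following is true. Let $U'$ be a site of scale $r$ created at time
$t$. Until time $t+\tau_*r^2$, no $\delta$-cylindrical point of scale
$\tilde r$ lies within distance $3\tilde r/(4\delta)$ of $U'$.
\end{lemma}

\begin{proof}
Consider the first violation. No other surgery has touched $U'$ before
it. By (D), for small $\tau_*$ the curves in Proposition \ref{surg}(iv)
still have length at most $2C_0r$, and $R\le2C_0r^{-2}$ on them. Hence
$\tilde r\ge r/(2\sqrt{C_0})$, and one of these curves lies in the
compact ball of radius $\tilde r/\delta$. But $\gamma$ still drops by
$c_0/2$ along the curve, while it is almost constant on the ball.
\end{proof}

In particular the sites at one time are disjoint. Each contains a ball
of radius comparable to $\sqrt{t/A}$ or larger, so there are finitely
many. We come to the main estimate.

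\begin{proposition}\label{bound}
If $\sigma=\sigma(n,\beta)$ is small enough, and the assumptions hold up
to and including $M_l$, then $u>0$ on
$\Omega_l(5)\times[t_l,t_{l+1}]$.
\end{proposition}

\begin{proof}
Suppose this fails for a sequence of local solutions with $\sigma\to0$.
We suppress the index of the sequence. By a \emph{null point} we mean a
sequence $(x,t_{l'})$ with $l'\le l$, $x\in\Omega_{l'}(5)$ and
$u(x,t_{l'})\to0$.

Since $\gamma\le\beta_0$, we have $tR\to\infty$ wherever $u\le o(1)$. By
(D), along a worldline through such a point $u$ changes by $O(A^{-1})$
during one stage. So the failure gives a null point in $M_l$. We always
rescale at a null point $(x,t)$ so that $R(x,t)=1$. Its depth then tends
to infinity, and the length of a stage tends to zero. All times chosen
below are among the $t_{l'}$, and refer to the orbifolds $M_{l'}$.

Step 1: \emph{There are $r_0,\tau_0>0$, depending only on $n$, such that
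for a null point $(x,t)$ the ball $B_t(x,r_0)$ exists on $[t-\tau_0,t]$.
On this region, the metric and $R$ vary by a factor at most $2$, and
$u\le c_0/2$. For each fixed $\theta>0$, we have $u\to0$ uniformly on
$B_t(x,r_0/2)\times[t-\tau_0,t-\theta]$.}

Follow the ball backwards in time. Between surgeries, (D) controls the
changes of $g$, $R$ and $u$. Backwards across a surgery $u$ does not
increase. As long as $u\le c_0/2$, the ball meets no new part. If a
surgery changes the metric somewhere on the ball, then its site contains
the ball. By Lemma \ref{sep} this happens at most once. This proves the
first assertions.

Pull back to a Euclidean ball by the exponential map at $(x,t)$. By
\eqref{evol}, (D) and Proposition \ref{surg}(iii),
$$\partial_tu-a^{ij}\partial_i\partial_ju-b^i\partial_iu\ge-C\sigma,$$
with uniformly elliptic and bounded coefficients. Also $u$ is positive
and uniformly Lipschitz in space, and its one possible jump is upward.
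Suppose $u(y,t')\ge2\mu$ for a fixed $\mu>0$, with $t'\le t-\theta$.
Compare $u+C\sigma(s-t')$, for $s\in[t',t]$, with
$$\mu e^{-N(s-t')}\big(1-|\xi-\xi(s)|^2/r_1^2\big)_+^2 .$$
Here $\xi(s)$ moves linearly from $y$ to the origin. For fixed small
$r_1$ and fixed large $N$, this is a subsolution lying below $u$ at time
$t'$. Thus $u(x,t)\ge\mu e^{-N\tau_0}-C\sigma$, a contradiction.

Step 2: \emph{Put $\tau_1=\tau_0/100$. Let $(x,t)$ be null, and let
$t-t'\to\theta\in(0,\tau_1]$. Suppose that at time $t'$ a path of
bounded length, on which $\frac14\le R\le4$, joins $x$ to $y$. Then $y$
survives to a time $t'+\theta/2+o(1)$ and is null there.}

Divide the path into a fixed number $N$ of pieces of length at most
$r_0/100$, with endpoints $y_0=x,\dots,y_N=y$. We claim that $y_a$ is
null at a time $t-a\theta/(2N)+o(1)$, with $\frac18\le R\le8$ there. If
this holds for $y_a$, then its region from Step 1 reaches back to $t'$,
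and the inner half of that region contains the next piece of the path.
So Step 1 gives the claim for $y_{a+1}$.

Step 3: \emph{If $(x,t)$ is null and $t-t'\to\theta\in(0,\tau_1/2]$,
then at $(x,t')$ the curvature subconverges to that of a cylinder of
rank at most $k$, and all its derivatives tend to zero.}

Suppose that a surgery changes the metric on $B_t(x,r_0/2)$ at a time in
$[t-\tau_1,t-\theta/2]$. By Proposition \ref{surg}(iii),(iv), a path as
in Step 2 joins $x$ to a point of the new part, where $u\ge c_0$. But
Steps 2 and 1 give $u\le c_0/2$ at that point. So the flow is smooth on
this region.

By (F2), its pullback subconverges smoothly in the interior. Since
$u\to0$ and the oscillation of $\sigma\log(1+tR)$ tends to zero,
$\gamma$ is constant in the limit. By \eqref{evol} and Proposition
\ref{alg}, the limit has parallel, cylindrical curvature. The rank is at
most $k$ because $\gamma\le\beta_0$.

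Step 4: Take a null point $(x,t)$ and a time $t'$ with
$t-t'\to\tau_1/10$. By Steps 2 and 3, the conclusion of Step 3 holds
uniformly at time $t'$ along all paths from $x$ of bounded length, for
as long as $\frac14\le R\le4$. In particular $\nabla R\to0$ along them,
so this restriction never takes effect. Hence $x$ is
$\delta$-cylindrical at time $t'$, and $t'R\ge1$. But no such point is
left after the surgeries at time $t'$.
\end{proof}

We fix such a $\sigma$. From now on all constants depend only on $n$ and
$\beta$.

\subsection{Distances}

Let $p\in\Omega_l(5)$. If $p$ lies in no site at time $t_{l+1}$, its
\emph{successor} in $M_{l+1}$ is $p$ itself. If $p\in U$, every point of
$U'$ is a successor. Each point of $M_{l+1}$ is a successor of some
point. Iterated successors are called \emph{descendants}.

\begin{lemma}\label{distance}
If $p_+,p'_+\in M_{l+1}$ are successors of $p,p'\in M_l$, then
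\begin{align*}
\dep(p_+)&\ge\dep(p)-C\lambda_l,\\
d(p_+,p_+')&\ge\min\{d(p,p'),\dep(p)\}-C\lambda_l .
\end{align*}
\end{lemma}

\begin{proof}
By (F3), the flow and the restriction to $\Omega_l(5)$ cost at most
$C\lambda_l$. Any single surgery costs at most $r/\delta\le C\lambda_l$.
Indeed, the parts of a path before its first and after its last visit to
$U'$ are paths in the old orbifold, and $U$ has diameter at most
$r/(4\delta)$.

By Proposition \ref{surg}(v), a surgery costs nothing unless its site
contains $p'$ or its center is within $r/(4\delta)$ of the current
position of $p$. The first case occurs at most once. So does the second.
Indeed, after such a surgery either $p$ lies in a site, or it lies
within $r/(4\delta)$ of a site and $R(p)$ is close to $r^{-2}$. In both
cases Lemma \ref{sep} excludes another one.
\end{proof}

Summing over $l$, the total loss is at most a constant $C_1(n,\beta)$.

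\subsection{The complete solution}

\begin{theorem}\label{flow}
Let $(M,g_0)$ be complete, with $R\ge1$ and $\gamma\le\beta$. There are
complete Ricci flows on orbifolds $M_l\times[t_l,t_{l+1}]$,
$l\in\mathbb Z$, with $|Rm|\le C/t$, such that:

(a) $M_{l+1}$ arises from $M_l$ by a locally finite family of disjoint
surgeries;

(b) each compact set $K\subset M$ lies in $M_l$, untouched by surgery,
for all $l\le l(K)$, and only finitely many surgeries meet its
descendants;

(c) each point of $M_l$ descends from a point of $M$, and descendants
$p_l,p_l'$ of $p,p'$ satisfy $d_{g_0}(p,p')\le d(p_l,p_l')+C_1$;

(d) $M_l$ is empty for large $l$.
\end{theorem}

\begin{proof}
Start a local solution from $(B(x_0,i),g_0)$ at a time $t_{l_i}$. Let
$l_i\to-\infty$ so fast that the assumptions hold initially. By Lemma
\ref{PD} and Proposition \ref{bound}, these solutions can be continued
through all stages with $t\le2n$.

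Let $K$ be compact, and suppose $R\le N$ on its $1$-neighborhood. By (P)
we have $\Box R\le CR^2$. At each stage apply Lemma \ref{mp} to
$R-\psi(t)$, where $\psi'=C\psi^2$. The losses $\lambda_l$ and the
errors $\eps_l$ are summable, and a site cannot meet a point with
$tR<\frac12$. So there is $l(K)$, independent of $i$, such that up to
stage $l(K)$ a fixed neighborhood of $K$ is untouched and has $R\le2N$.
By (F2) the flows subconverge smoothly there.

Let $K_l$ be the set of descendants of $K$ at stage $l$. By Lemma
\ref{distance} its depth tends to infinity with $i$. Suppose that the
$s$-neighborhoods of $K_l$ converge smoothly. By (F2) the flows of stage
$l$ subconverge in their interior. The number of sites there is bounded,
as they are disjoint and contain balls of a definite radius. So the
surgeries subconverge too. By Lemma \ref{distance}, the
$(s-C\lambda_l)$-neighborhoods of $K_{l+1}$ then subconverge smoothly.

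Since $\sum\lambda_l<\infty$, a diagonal argument over $K$, $s$ and $l$
gives complete limits. They satisfy (a)--(c), the last by Lemma
\ref{distance}. In the limit $R\ge\frac12$, and surgery does not lower
$\inf R$. As $\Box R\ge\frac2nR^2$, the maximum principle shows that
$M_l$ is empty once $t_l>n$.
\end{proof}

\section{Proof of Main Theorem}

Take the solution of Theorem \ref{flow}. Each surgery has a base $D$, a
compact orbifold of dimension at most $k$. Sites have bounded diameter.
So by (c), the points of $M$ with a descendant in a given site form a
set of diameter at most $C(n,\beta)$.

\begin{proof}[Proof of (1)]
At a surgery, identify $\partial D$ with the zero section of the disc
bundle that is glued in. There is a continuous map from the orbifold
before surgery to the union of $D$ and the orbifold after surgery. It is
the identity outside the site, the radial map over $\{z\le z_1\}$, and
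the bundle projection over $D$.

Work backwards from the extinction time, attaching each $D$ to the union
of the later bases by the map of $\partial D$ obtained in this way. This
gives a space $Y$ and a map $F:M\to Y$. By (b), $F$ is continuous, and
$Y$ is a locally finite union of compact metrizable sets. Moreover $Y$
is a countable union of compact subsets of the sets
$D\setminus\partial D$. By the sum theorem of dimension theory,
$\dim Y\le k$.

If $F(p)=F(p')\in D\setminus\partial D$, then $p$ and $p'$ both have a
descendant in the site of $D$. So the fibers of $F$ have diameter at
most $C(n,\beta)$, and $F$ is proper. Each point of $Y$ therefore has a
neighborhood whose preimage has diameter at most $C(n,\beta)+1$. Refine
this cover of $Y$ to multiplicity $k+1$ and pull it back.
\end{proof}

\begin{proof}[Proof of (2)]
One direction is Proposition \ref{examples}. For the other, let $W_l$ be
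empty for large $l$. Given $W_{l+1}$ with boundary $M_{l+1}$, attach to
it, for each surgery at time $t_{l+1}$, the disc bundle over $D$ along
the disc bundle over $\partial D$. By Proposition \ref{surg}(i), the
result $W_l$ has boundary $M_l$. By section 2, each surgery contributes
finitely many handles of index at most $k$.

Suppose that a handle rests on a handle of a different surgery. Then the
points in the site of the former have descendants in the site of the
latter. By (b) and (c), a given site is related in this way, in either
direction, to only finitely many others. So the handles can be attached
in a single sequence, and $W=\bigcup_lW_l$ is an orbifold
$k$-handlebody. Its boundary consists of the points that lie in $M_l$
for all sufficiently negative $l$. By (b) and (c), this is $M$.
\end{proof}

\section{Appendix}

We prove Proposition \ref{alg}. The notation is local to this section,
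and all implied constants are absolute. Put $\kappa=\eps n\ge1$.

For a symmetric matrix $S$ with eigenvalues $a_i$, the operator
$S\wedge S$ has eigenvalues $a_ia_j$ on the forms $e_i\wedge e_j$. An
operator with eigenvalues $K_{ij}$ on these forms has
$Q_{ij}=K_{ij}^2+\sum_{l\ne i,j}K_{il}K_{jl}$. The trilinear form
obtained by polarizing $Q$ is symmetric, and $Q$ maps Weyl operators to
Weyl operators \cite{BW}. By the Cauchy--Schwarz inequality,
$\|Q(\cR)\|=O(\|\cR\|^2)$. Finally, $\cB=2\la\cR,Ric\wedge Ric\ra$.

\medskip
Step 1: Solving the Gauss equation. Scale so that $R=n(n-1)$. By
\eqref{cone}, $|W|^2=O(\eps n^2)$ and $|Ric^\circ|^2=O(\eps n^3)$. So
the Ricci eigenvalues satisfy $r_i=O(\eps n^2)$ and $\sum|r_i|=O(n^2)$.

For $H\in[n/2,2n]$, the smaller root of $a_i(H-a_i)=r_i$ is
$(1+O(\eps))r_i/H$. Hence $\sum a_i=H$ for some $H=n(1+O(\eps))$. The
root is an $O(1/n)$-Lipschitz function of $r_i$, so
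$\sum(a_i-H/n)^2=O(\kappa)$. Let $S=\mathrm{diag}(a_i)$. Then
$\cR_0=S\wedge S$ has the same Ricci tensor as $\cR$, so $\cD=\cR-\cR_0$
is a Weyl operator.

Multiply $S$ by a factor $1+O(\eps)$, and $\cR$ by its square, so that
$$\sum a_i=\sum a_i^2=:m=n(1+O(\eps)).$$
Put $\nu=m-1$, $b_i=a_i-1$, $\ell_i=a_i-a_i^2$, and
$$L=\sum\ell_i^2,\qquad e=\sum a_i\ell_i=\sum b_i\ell_i,\qquad d=\|\cD\| .$$
Then $r_i=\nu a_i+\ell_i$ and $|b|^2=n-m=O(\kappa)$. The Weyl part of
$\cR_0$ is that of $b\wedge b$, and so has norm $O(\kappa)$. Therefore
\begin{equation}\label{sizes}
a_i^2=O(\kappa),\quad L=O(\kappa^2),\quad e^2=O(\kappa L),\quad
d=O(\sqrt\eps\,n).
\end{equation}
Let $\mu=\gamma/4=\|\cR\|^2/|Ric|^2$. We must estimate
\begin{align*}
\Psi&=\la Q(\cR),\cR\ra-\mu\cB\\
&=\big(\la Q(\cR),\cR\ra-\nu\|\cR\|^2\big)-\mu\big(\cB-\nu|Ric|^2\big).
\end{align*}
We insert $\cR=\cR_0+\cD$ in the last line, keeping $\mu$ as it is.

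\medskip
Step 2: The terms without $\cD$. Let $p_s=\sum a_i^s$. From
$a_i^2=a_i-\ell_i$ and $a_i^3=a_i-(1+a_i)\ell_i$ we get
\begin{gather*}
p_3=m-e,\qquad p_4=m-2e+L,\\
p_6=m-4e+O(\kappa L),\qquad\sum a_i^3\ell_i=e+O(\kappa L).
\end{gather*}
With $\cB_0=2\la\cR_0,Ric\wedge Ric\ra$, it follows that
\begin{align*}
|Ric|^2&=\nu^2m+2\nu e+L,\\
2\|\cR_0\|^2&=m^2-p_4=\nu m+2e-L,\\
2\la Q(\cR_0),\cR_0\ra&=m^3-3mp_4+p_3^2+p_6\\
&=\nu^2m+4\nu e-3mL+O(\kappa L),\\
\cB_0&=\Big(\sum a_ir_i\Big)^2-\sum a_i^2r_i^2\\
&=\nu^3m+4\nu^2e-\nu^2L+O(n\kappa L).
\end{align*}
Write $2\nu\mu=1+\theta$. The first two lines give
$$\theta|Ric|^2=-mL+\nu\big(4\la\cR_0,\cD\ra+2d^2\big),$$
so that
\begin{equation}\label{theta}
\theta=O\big((L+\kappa d+d^2)/n^2\big)=O(\eps).
\end{equation}
The terms of $\Psi$ without $\cD$ add up to
$$(\nu e-mL)-(1+\theta)\Big(\nu e-\frac{\nu L}2\Big)+O(\kappa L)
=-\frac m2L-\theta\nu e+O(\kappa L).$$
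By \eqref{sizes} and \eqref{theta}, $\theta\nu e=O(\kappa(L+d^2))$.

\medskip
Step 3: The terms linear in $\cD$. They equal $\la Z,\cD\ra$, where
$$Z=3Q(\cR_0)-2\nu\cR_0-2\mu\,Ric\wedge Ric .$$
We have
$Q(\cR_0)_{ij}=\nu a_ia_j+a_ia_j(\ell_i+\ell_j)+\ell_i\ell_j$, and hence
$$Z_{ij}=(3a_i-1)\ell_ia_j+(3a_j-1)\ell_ja_i
+\Big(3-\frac1\nu\Big)\ell_i\ell_j-\frac\theta\nu r_ir_j .$$
A sum $\sum_{i\ne j}v_iw_j\cD_{ijij}$ is $O(|v||w|d)$. Since $\cD$ has
zero Ricci tensor, the sum does not change when constants are added to
$v$ or $w$. So we may replace the last factors $a_j,a_i$ in the first
two terms by $b_j,b_i$, and $r$ by $\nu b+\ell$. This gives
$$\la Z,\cD\ra=O\big(\kappa\sqrt L\,d+Ld+|\theta|n\kappa d\big)
=O\big(\kappa(L+d^2)\big).$$

\medskip
Step 4: The remaining terms. Since $Q(\cD)$ is a Weyl operator, they are
$$-\nu d^2+3\la Q(\cD),\cR_0\ra+\la Q(\cD),\cD\ra
=-\nu d^2+O(\kappa d^2+d^3).$$
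Altogether, for small $\eps$,
$$\Psi=-\frac m2L-\nu d^2+O\big(\sqrt\eps\,n(L+d^2)\big)
\le-\frac n4(L+d^2).$$
If $\Psi=0$, then $\cD=0$ and each $a_i$ is $0$ or $1$. So $\cR$ is the
curvature operator of a round cylinder. \qed

\end{document}
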